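\documentclass{amsart}

\numberwithin{equation}{section}

\usepackage{amssymb}
\usepackage{booktabs}
\usepackage{hyperref}

\newtheorem{introthm}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\ff}{{\mathbb F}}
\newcommand{\zz}{{\mathbb Z}}
\newcommand{\qq}{{\mathbb Q}}
\newcommand{\rr}{{\mathbb R}}
\newcommand{\cc}{{\mathbb C}}
\newcommand{\pp}{{\mathbb P}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\NS}{\operatorname{NS}}
\newcommand{\Res}{\operatorname{Res}}

\begin{document}
\title{On rational curves and rational points of Kummer surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that an abelian surface over a field $k$ of characteristic zero,
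not geometrically isogenous to the square of an elliptic curve, is a
quotient over $k$ of a hyperelliptic Jacobian. Nothing is assumed about
its polarizations or its torsion points. It follows that the rational
points of its Kummer surface are Zariski-dense, with no extension of the
ground field. If $k$ is a number field, then the surface has infinitely
many quadratic twists of positive rank and it has infinite rank over the
maximal abelian extension of $k$. This answers a question of Frey and
Jarden for all such surfaces.
\end{abstract}
\maketitle

\section*{Introduction}
Let $A$ be an abelian surface over a field $k$ of characteristic zero and
let $X$ be its {\em Kummer surface}, the minimal resolution of $A/\pm1$.
For $d\in k^*$ let $A^d$ be the quadratic twist of $A$ by $d$. The
exceptional curve of $X$ over the origin is isomorphic to $\pp^1_k$, so
$X$ always has rational points. The rational points outside the
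exceptional curves are the images of the points of the groups $A^d(k)$
which are not $2$-torsion.

Two classical problems ask for many points of the second kind when $k$ is
a number field. The first is whether $X(k)$ is Zariski-dense. The second,
raised by G.~Frey and M.~Jarden~\cite{FJ} for all non-zero abelian
varieties and solved by them for elliptic curves, is whether $A$ has
infinite rank over the maximal abelian extension $k^{\rm ab}$.

By work of F.~Bogomolov and Yu.~Tschinkel~\cite{BT}, the rational points of
$X$ become dense after a finite extension of $k$. The results over $k$
itself that we know of concern principally polarized surfaces. Products of
elliptic curves are treated by J.-F.~Mestre~\cite{Me} and by M.~Kuwata and
L.~Wang~\cite{KW}. In~\cite{ALT} M.~Artebani, A.~Laface and D.~Testa
identify the K3 surface of B\"uchi's five squares problem with the Kummer
surface of a genus two Jacobian, and prove density for it and for a
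two-dimensional family containing it; the non-trivial integral points of
that surface have recently been shown to be finite in number~\cite{Wu}. For
the Hilbert property of Jacobian Kummer surfaces see~\cite{GH}. The
question of Frey and Jarden has a positive answer for quotients of
Jacobians of abelian covers of the line~\cite{RW,Pe}, in particular for
Jacobians of genus two. However, an abelian surface need not be isogenous
over $k$ to a principally polarized one, and then it comes with no obvious
hyperelliptic curve defined over $k$. We show that such a curve exists.

\begin{introthm}\label{main}
Let $k$ be a field of characteristic zero and let $A$ be an abelian surface
over $k$ which is not isogenous over $\bar k$ to the square of an elliptic
curve. Then there are a hyperelliptic curve $\Gamma\colon y^2=f(t)$, with
$f\in k[t]$, and a morphism $j\colon\Gamma\to A$ defined over $k$, such that
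$j(t,-y)=-j(t,y)$ and the induced homomorphism $J\Gamma\to A$ is surjective.
\end{introthm}

In particular the theorem holds for every geometrically simple abelian
surface. The hypothesis on $A$ cannot be removed, even if $A$ is simple
over $k$ (Example~\ref{counter}). There is no analogue in higher
dimension either, since a very general abelian variety of dimension at
least three contains no hyperelliptic curves~\cite{Pi}.

\begin{introthm}\label{points}
Let $A$ be as in Theorem~\ref{main}, let $X$ be its Kummer surface and
assume that $k$ is finitely generated over $\qq$.
\begin{enumerate}
\item\label{p1} The set $X(k)$ is Zariski-dense in $X$.
\item\label{p2} For infinitely many classes $d\in k^*/k^{*2}$ the group
$A^d(k)$ is Zariski-dense in $A^d$.
\item\label{p3} The rank of $A$ is infinite over the compositum of the
quadratic extensions of $k$, and hence over $k^{\rm ab}$.
\item\label{p4} If $k=\qq$ and $S$ is a finite set of places, then the
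closure of $X(\qq)$ in $\prod_{v\in S}X(\qq_v)$ has non-empty interior.
\end{enumerate}
\end{introthm}

Since $A$ is always defined over a finitely generated field,
statement~\eqref{p1} holds over any field of characteristic zero. We do not
know whether Theorem~\ref{points} holds for all the surfaces which are
geometrically isogenous to a square.

Our starting point is the curve which computes the Seshadri constant of a
polarization at the origin. Its construction from a Pell equation is due to
A.~Steffens~\cite{St} and to Th.~Bauer and T.~Szemberg~\cite{BS}, and the
corresponding $(-2)$-class on a general Kummer surface is studied by
X.~Roulleau and A.~Sarti~\cite{RS}. When the curve is Galois invariant, a
parity argument shows that its image in $X$ is isomorphic to $\pp^1_k$. The
main difficulty is that, if $A$ has real or quaternionic multiplication
over $\bar k$, the curve may have several conjugates. We show that this
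forces a rigid configuration. From it we produce a symmetry of the ample
cone which commutes with the Galois action and moves the exceptional curve
over the origin.

Section~\ref{se-ks} describes the Picard lattice of a Kummer surface and
gives two criteria for the existence of rational curves over $k$. In
Section~\ref{se-sub} we determine the Galois orbits of the Seshadri curves.
In Section~\ref{se-ef} we construct elliptic fibrations of positive rank
for the cases left open there. Theorem~\ref{main} is proved in
Section~\ref{se-hyp} and Theorem~\ref{points} in Section~\ref{se-rp}.

\section{Kummer surfaces}\label{se-ks}
We write $\bar A$ and $\bar X$ for the base changes to $\bar k$, $\Gal$ for
the group $\Gal(\bar k/k)$ and $\rho$ for the rank of $\NS(\bar A)$. If
$\bar A$ is simple, then $\rho\leq3$, the even lattice $\NS(\bar A)$ has no
non-zero isotropic vectors, and every non-zero effective divisor on
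$\bar A$ is ample.

\subsection{The Picard lattice}
Let $b\colon\tilde A\to\bar A$ be the blow-up of $A[2]\cong\ff_2^4$, with
exceptional curves $\tilde E_a$. Let $\pi\colon\tilde A\to\bar X$ be the
double cover and let $E_a=\pi(\tilde E_a)$ be the {\em exceptional curves}
of $\bar X$. We put $N=\Pic(\bar X)$ and we denote a class $D\in N$ by
$(\xi;m)$, where
\[
 \pi^*D=b^*\xi-\sum_{a\in A[2]}m_a\tilde E_a,
 \qquad \xi\in\NS(\bar A),\quad m_a=D\cdot E_a .
\]
The intersection form is
\begin{equation}\label{form}
 (\xi;m)\cdot(\xi';m')=\frac12\Big(\xi\cdot\xi'-\sum_a m_am'_a\Big).
\end{equation}
We will use the classes $h(\xi)=(2\xi;0)$ and $\delta=\frac12\sum_aE_a$.
They satisfy
\[
 h(\eta)\cdot(\xi;m)=\eta\cdot\xi,\qquad
 \delta\cdot(\xi;m)=\tfrac12\textstyle\sum_am_a,\qquad
 \delta\cdot E_0=-1,\qquad\delta^2=-8.
\]
If $L\in\NS(\bar A)$ is ample, then $h(L)$ is nef and $r\,h(L)-\delta$ is
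ample for large $r$.

For $\xi\in\NS(\bar A)$ let $e_\xi$ be the alternating form on $A[2]$
obtained by reducing the Riemann form of $\xi$ modulo two. It is linear in
$\xi$, it vanishes if and only if $\xi\in2\NS(\bar A)$, and its Pfaffian is
$\xi^2/2$ modulo two. A function $q\colon A[2]\to\ff_2$ is {\em quadratic}
if it is a polynomial of degree at most two; its {\em polar form} is
$q(a+a')+q(a)+q(a')+q(0)$. Recall that a non-zero quadratic function takes
the value $1$ at least four times, with equality only for the
characteristic function of an affine plane. If $V\subset A[2]$ is a
two-dimensional subspace, then the polar form of its characteristic
function $1_V$ is the unique alternating form with radical $V$.

\begin{lemma}\label{lattice}
A pair $(\xi;m)\in\NS(\bar A)\times\zz^{A[2]}$ belongs to $N$ if and only if
$m$ modulo two is a quadratic function with polar form $e_\xi$.
\end{lemma}
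\begin{proof}
A non-exceptional curve of $\bar X$ corresponds to a symmetric divisor of
$\bar A$ with multiplicities $m_a$. Their parities form a quadratic
function with polar form $e_\xi$ by~\cite[\S4.7]{BL}, so the condition is
necessary. Every $\xi$ is the class of a symmetric divisor, whose strict
transform descends to $\bar X$. Thus it is enough to prove sufficiency for
$\xi=0$, where it is Nikulin's description of the Kummer
lattice~\cite{Ni}.
\end{proof}

\subsection{Rational curves over the ground field}
We recall some facts on K3 surfaces, see~\cite[Chapters~2, 8 and~11]{Hu}. A
{\em root} is a class $\alpha\in N$ with $\alpha^2=-2$, and exactly one of
$\pm\alpha$ is effective. The hyperplanes orthogonal to the roots are
locally finite in the positive cone and divide it into chambers. The Weyl
group $W$ acts simply transitively on the chambers. One of them is the ample
cone, and its walls correspond to the smooth rational curves, or
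{\em $(-2)$-curves}. Every isotropic class in the closure of the positive
cone is $W$-equivalent to a nef class. A primitive nef isotropic class is
the class of a fiber of an elliptic fibration, possibly without sections.

We say that a $(-2)$-curve is {\em good} if it is not exceptional, it is
defined over $k$ and it is isomorphic to $\pp^1_k$.

\begin{lemma}\label{parity}
A Galois invariant non-exceptional $(-2)$-curve which has odd intersection
with some class in $N^{\Gal}$ is good.
\end{lemma}
\begin{proof}
Since $E_0\cong\pp^1_k$, the set $X(k)$ is not empty, so that
$N^{\Gal}=\Pic(X)$. Hence the curve is a conic over $k$ with a line bundle
of odd degree.
\end{proof}

\begin{lemma}\label{symmetry}
Let $g$ be an isometry of $N$ which commutes with $\Gal$, preserves the
positive cone and sends effective roots to effective roots. If the orbit of
$E_0$ under $g$ is infinite, then $X$ contains a good curve.
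\end{lemma}
\begin{proof}
The isometry $g$ preserves the ample cone, so it permutes the classes of the
$(-2)$-curves. The classes $g^i(E_0)$ and $g^i(\delta)$ are Galois invariant
and their product is $-1$. For some $i$ the curve $g^i(E_0)$ is not
exceptional, and Lemma~\ref{parity} applies.
\end{proof}

\section{Submaximal curves}\label{se-sub}
In this section and in the next one $\bar A$ is simple. Let
$L\in\NS(\bar A)$ be an ample class. An irreducible non-exceptional curve
$C=(\xi;m)$ of $\bar X$ is {\em $L$-submaximal} if
\[
 L\cdot\xi<m_0\sqrt{L^2}.
\]
The following lemma is the argument of~\cite{St,BS}, read on the Kummer
surface.

\begin{lemma}\label{pell}
If $L^2$ is not a square, then there is an $L$-submaximal curve.
\end{lemma}
\begin{proof}
Choose positive integers with $y^2-L^2x^2=1$. Then $D=x\,h(L)-yE_0$ is a
root, and it is effective since $D\cdot h(L)>0$. Let $(\xi_i;m^i)$ be the
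non-exceptional components of a divisor in $|D|$, repeated according to
their multiplicities. We have $\sum L\cdot\xi_i=2xL^2$ and
$\sum m^i_0\geq D\cdot E_0=2y>2x\sqrt{L^2}$. Thus one of the components is
$L$-submaximal.
\end{proof}

Given an $L$-submaximal curve $C=(\xi;m)$ we put $\mu=m_0$ and we write
$\xi=sL+\lambda$, with $s\in\qq$ and $\lambda\cdot L=0$. We have
$0<s\sqrt{L^2}<\mu$. By the Hodge index theorem $|\lambda|^2=-\lambda^2$
defines a Euclidean norm on the orthogonal complement of $L$, which has
dimension $\rho-1$.

\begin{lemma}\label{types}
An $L$-submaximal curve $C$ is a $(-2)$-curve of one of the following types.
\begin{itemize}
\item[(I)] $C=h(\eta)-\nu E_0$, with $\eta\in\NS(\bar A)$ and $\nu$ an odd
integer. In this case $|\lambda|<2$.
\item[(II)] The integer $\mu$ is odd and there is a two-dimensional subspace
$V\subset A[2]$ such that $m_a=1_V(a)$ for all $a\neq0$. In this case
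$|\lambda|<1$, $\xi^2=\mu^2-1$ and $V$ is the radical of $e_\xi$.
\end{itemize}
If $C$ is Galois invariant, then it is good.
\end{lemma}
\begin{proof}
By~\eqref{form} we have
\[
 2C^2=(s^2L^2-\mu^2)-|\lambda|^2-\sum_{a\neq0}m_a^2<0 .
\]
Thus $C^2=-2$ and $|\lambda|^2+\sum_{a\neq0}m_a^2<4$. In particular the
integers $m_a$ with $a\neq0$ are $0$ or $1$, and at most three of them are
$1$. By Lemma~\ref{lattice}, the function $m$ modulo two is either zero or
the characteristic function of a plane through the origin. In the first
case $e_\xi=0$, so that $\xi=2\eta$ and $\mu=2\nu$, and
$\nu^2=\eta^2+1$ is odd. The second case is type~(II). The last statement
follows from Lemma~\ref{parity}, since $C\cdot\delta=\nu$ in type~(I) and
$C\cdot E_0=\mu$ in type~(II).
\end{proof}

\begin{lemma}\label{pairs}
There is at most one $L$-submaximal curve of type {\rm(I)}, and there are at
most $\rho$ of type {\rm(II)}. Two distinct curves $C,C'$ of type {\rm(II)}
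satisfy
\[
 C\cdot C'=0,\qquad V\cap V'=0,\qquad \xi\cdot\xi'=\mu\mu'.
\]
\end{lemma}
\begin{proof}
Let $C\neq C'$ be $L$-submaximal. Since $ss'L^2<\mu\mu'$,
formula~\eqref{form} gives
\begin{equation}\label{two}
 0\leq 2\,C\cdot C'+\sum_{a\neq0}m_am'_a<\lambda\cdot\lambda'
 \leq|\lambda|\,|\lambda'|.
\end{equation}
If both curves have type~(I), then $C\cdot C'$ is even and smaller than two.
Thus $C$, $C'$ and the curves $E_a$ with $a\neq0$ are $17$ disjoint
$(-2)$-curves, while a K3 surface contains at most $16$ by~\cite{Ni}.

If both have type~(II), then the right hand side of~\eqref{two} is smaller
than one, which gives the three equalities. Moreover
$\lambda\cdot\lambda'>0$, that is $\lambda$ and $\lambda'$ form an obtuse
angle. A Euclidean space of dimension $\rho-1$ contains at most $\rho$
vectors with pairwise obtuse angles.
\end{proof}

Suppose now that $L$ is Galois invariant. Then $\Gal$ permutes the
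$L$-submaximal curves, preserving the type and the integer $\mu$. We call
{\em cluster} a Galois orbit $C_1,\dots,C_n$, with $n\geq2$, of
$L$-submaximal curves for some such $L$. By Lemma~\ref{pairs} the curves of a
cluster are disjoint and of type~(II), their planes $V_1,\dots,V_n$ are
pairwise complementary, and $2\leq n\leq\rho\leq3$. Their classes
$\xi_1,\dots,\xi_n$ and the Galois invariant class $\ell=\sum\xi_i$ satisfy
\begin{equation}\label{cluster}
 \xi_i^2=\mu^2-1,\qquad \xi_i\cdot\xi_j=\mu^2\ \ (i\neq j),\qquad
 \ell^2=n(n\mu^2-1)\equiv2\pmod 4 .
\end{equation}

\begin{proposition}\label{ranktwo}
If there is a cluster and $\NS(\bar A)^{\Gal}$ has rank at least two, then
$X$ contains a good curve.
\end{proposition}
\begin{proof}
By~\eqref{cluster} the differences $\xi_i-\xi_j$ span a negative definite
lattice of rank $n-1$, which is orthogonal to $\NS(\bar A)^{\Gal}$. Thus
$n=2$, $\rho=3$ and $\NS(\bar A)^{\Gal}=(\xi_1-\xi_2)^\perp$. The classes
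\[
 D_i=2C_i+\sum_{a\in V_i\setminus0}E_a=h(\xi_i)-\mu E_0\qquad(i=1,2)
\]
and the $E_a$ with $a\neq0$ are $17$ pairwise orthogonal roots. Their
orthogonal complement $\Pi\subset N$ has signature $(1,1)$. The space
$\Pi_\qq$ consists of the classes
\[
 x=h(\eta)-yE_0,\qquad \eta\in\NS(\bar A)^{\Gal}_\qq,\quad
 \eta\cdot\xi_1=\eta\cdot\xi_2=\mu y,
\]
so that $\Gal$ acts trivially on $\Pi$. By Witt's cancellation theorem
$h(\NS(\bar A))_\qq$ is isometric to $\Pi_\qq\oplus(-2)$, hence $\Pi$ is
anisotropic. Therefore $\Pi$ has an isometry of infinite order, with no
non-zero periodic vectors, preserving its positive cone. A power of it
extends, by the identity on $\Pi^\perp$, to an isometry $g$ of $N$. This
commutes with $\Gal$.

Suppose that $X$ contains no good curves. We claim that every class
$x\in\Pi$ in the positive cone is nef. After scaling we can assume that
$\eta$ is integral. Then $\eta$ is ample and $0<y<\sqrt{\eta^2}$, so that
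$C_1$ and $C_2$ are $\eta$-submaximal. An irreducible curve $C$ with
$C\cdot x<0$ is not exceptional, is different from $C_1$ and $C_2$, and is
$\eta$-submaximal as well. It is not Galois invariant by
Lemma~\ref{types}, hence it belongs to a second cluster. This gives at least
four $\eta$-submaximal curves of type~(II), contradicting
Lemma~\ref{pairs}. The claim follows.

Let $\alpha$ be an effective root. If $\alpha\in\Pi^\perp$, then
$g(\alpha)=\alpha$. Otherwise, by the claim, $\alpha$ is positive on the
positive cone of $\Pi$. The same then holds for $g(\alpha)$, which is thus
effective. Finally $E_0\cdot x=2y\neq0$, so that the orbit of $E_0$ is
infinite. Lemma~\ref{symmetry} gives a good curve, a contradiction.
\end{proof}

\section{Elliptic fibrations}\label{se-ef}
The isometry in the next lemma is the lattice counterpart of a translation
of infinite order along the fibers of an elliptic fibration.

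\begin{lemma}\label{translation}
Let $F\in N^{\Gal}$ be a primitive nef isotropic class with $F\cdot E_0>0$.
Assume that there is $u\in N^{\Gal}\setminus\qq F$ which is orthogonal to all
the components of all the members of $|F|$. Then $X$ contains a good curve.
\end{lemma}
\begin{proof}
The Eichler transvection
\[
 g(x)=x+(x\cdot F)\,u-\Big(x\cdot u+\frac{u^2}{2}\,x\cdot F\Big)F
\]
is an isometry of $N$ which commutes with $\Gal$ and fixes $F$. Let $\alpha$
be an effective root. If $\alpha\cdot F>0$, then $g(\alpha)\cdot F>0$, so
that $g(\alpha)$ is effective. If $\alpha\cdot F=0$, then $\alpha$ is a sum
of components of fibers and $g(\alpha)=\alpha$. Since
$g^i(E_0)\equiv E_0+i(E_0\cdot F)u$ modulo $F$, we can apply
Lemma~\ref{symmetry}.
\end{proof}

\subsection{Polarizations with square self-intersection}
When the Pell equation has only trivial solutions we use the pencil of a
$(1,2)$-polarization, studied by W.~Barth~\cite{Ba}.

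\begin{proposition}\label{square}
Assume that $L^2$ is a square for some Galois invariant ample class $L$.
Then $A$ is isogenous over $k$ to an abelian surface whose Kummer surface
contains a good curve.
\end{proposition}
\begin{proof}
We can assume that $L$ is primitive. Write $L^2=4r^2$, so that the kernel of
the polarization is $K(L)\cong(\zz/2r^2\zz)^2$. Its subgroup $2rK(L)$ has
order $r^2$, is Galois stable and is isotropic for the commutator pairing.
Thus $L$ descends to the quotient, and the descended class is unique, hence
Galois invariant. So we can assume that $L^2=4$.

The form $e_L$ is non-zero and degenerate, so its radical $V$ is a Galois
stable plane. By Lemma~\ref{lattice} we have a Galois invariant class
$F=(L;1_V)$, with $F^2=0$ and $F\cdot E_0=1$. It is effective by
Riemann--Roch. A sum of two ample classes on $\bar A$ has square at least
six, so every member of $|F|$ has the form $C+\sum n_aE_a$, where $C$ is
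irreducible. We have $C=(L;1_V+2n)$, and $C^2\geq-2$ gives
$\sum(1_V(a)+2n_a)^2\leq8$. Hence the member is either irreducible or has
two components, of classes $F-E_a$ and $E_a$ for some $a\notin V$. All these
components are orthogonal to $F$, so that $F$ is nef. The class
\[
 u=\sum_{a\in V\setminus0}E_a-3E_0
\]
is Galois invariant and it is orthogonal to $F$ and to $E_a$ for
$a\notin V$. We conclude by Lemma~\ref{translation}.
\end{proof}

\subsection{The fibrations associated to a cluster}
We need an equivariant form of a standard fact; compare~\cite{BLL}.

\begin{lemma}\label{weyl}
Let $G$ be a group of isometries of $N$ fixing an ample class $H$, and let
$v\in N^G$ be isotropic with $v\cdot H>0$. Then there is $w\in W$, commuting
with $G$, such that $w(v)$ is nef.
\end{lemma}
\begin{proof}
The class $v$ lies in the closure of a chamber, and finitely many walls
separate this chamber from the ample cone. Thus only finitely many effective
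roots are negative on $v$. It follows that the vectors $v+\varepsilon H$,
for all small $\varepsilon>0$, lie in one open chamber, which is then
$G$-stable. Let $w\in W$ be the unique element sending it to the ample cone.
Then $w(v)$ is nef, and $gwg^{-1}=w$ for all $g\in G$ by uniqueness.
\end{proof}

\begin{proposition}\label{rankone}
Assume that there is a cluster, that $\NS(\bar A)^{\Gal}$ has rank one and
that $A(k)$ has no points of order two. Then $X$ contains a good curve.
\end{proposition}

\begin{proof}
We keep the notation of~\eqref{cluster}. To treat all Galois actions at
once, we replace the image of $\Gal$ by a larger group of isometries.

\subsubsection*{Step~1: the group $G$}
Let $G_0\subset\GL(A[2])$ be the subgroup preserving all the forms $e_\xi$.
By Lemma~\ref{lattice} it acts on $N$ by isometries, fixing $\xi$ and
permuting the $m_a$. Let $G$ be the finite group of isometries of $N$
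generated by $G_0$ and by the image of $\Gal$. It fixes $E_0$, $\delta$ and
$h(\ell)$, so it fixes an ample class and permutes the $(-2)$-curves. It acts
on $\NS(\bar A)$ through a finite subgroup of $\GL_\rho(\zz)$, with
$\rho\leq3$, and it permutes the planes $V_1,\dots,V_n$. Thus the only primes
which can divide $|G|$ are $2$ and $3$.

We claim that the orbits of $G$ on $A[2]\setminus0$ are those of
Table~\ref{tab:orb}.

\begin{table}[h]
\begin{tabular}{c|c|l|l}
$n$ & $\rho$ & Orbits & Sizes\\
\midrule
$2$ & $2$ & $(V_1\cup V_2)\setminus0$, \ the rest & $6,\,9$\\[2pt]
$2$ & $3$ & $(V_1\cup V_2)\setminus0$, \ $\Delta\setminus0$, \ the rest
 & $6,\,3,\,6$\\[2pt]
$3$ & $3$ & $(V_1\cup V_2\cup V_3)\setminus0$, \ the rest & $9,\,6$
\end{tabular}
\vspace{5pt}
\caption{Orbits of $G$ on the points of order two}\label{tab:orb}
\end{table}

Write $A[2]=V_1\oplus V_2$ and $e_i=e_{\xi_i}$. If $\rho=2$, then the forms
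$e_\xi$ are spanned by $e_1$ and $e_2$, so that
$G_0=\GL(V_1)\times\GL(V_2)$. As $\Gal$ exchanges $V_1$ and $V_2$, we get the
first row.

If $\rho=3$, then the forms $e_\xi$ are spanned by $e_1$, $e_2$ and a unique
non-zero form $\beta$ which vanishes on $V_1\times V_1$ and on
$V_2\times V_2$. We check that the pairing
$\beta\colon V_1\times V_2\to\ff_2$ is non-degenerate. If $n=2$, then $\beta$
is Galois invariant. If it were degenerate, its two kernels would be
generated by points $a_i\in V_i$, and $a_1+a_2$ would be a rational point of
order two. If $n=3$, then $e_3$ is degenerate and it is non-zero on both
$V_1$ and $V_2$. Thus $e_3=e_1+e_2+\beta$, and the vanishing of its Pfaffian
$1+\det\beta$ gives the assertion.

We can therefore identify $V_1$ and $V_2$ with $\ff_2^2$ so that $\beta$ is
the determinant. Then $G_0$ is $\GL_2(\ff_2)$ acting diagonally, and the
diagonal $\Delta$ is the radical of $e_1+e_2+\beta$. The orbits of $G_0$ are
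$V_1\setminus0$, $V_2\setminus0$, $\Delta\setminus0$ and the set of the
remaining six points. The plane $\Delta$ is Galois stable if $n=2$ and it
equals $V_3$ if $n=3$. This proves the claim.

\subsubsection*{Step~2: the invariant lattice}
Let $\Lambda=N^G\subset N^{\Gal}$. An orthogonal basis of $\Lambda_\qq$ is
given by $h(\ell)$, $E_0$ and the sums of the exceptional curves over the
orbits in Table~\ref{tab:orb}. Thus $\Lambda$ has rank four or five, and its
discriminant equals $\ell^2$ up to sign, squares and powers of $2$ and $3$.

There is a prime $p\geq7$ at which $\ell^2$ has odd valuation. Indeed, if
$n=2$, then the lattice spanned by $\xi_1,\xi_2$ has determinant
$-(2\mu^2-1)$. Since $\NS(\bar A)$ is anisotropic, $2\mu^2-1$ is not a
square, and it is prime to $30$. If $n=3$, then $\ell^2=6c$, where
$c=(3\mu^2-1)/2$ is prime to $30$. The class $\xi_1+\xi_2-2\xi_3$ is
orthogonal to $\ell$ and has square $-6$, so that $c$ is not a square.

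The lattice $\Lambda$ is isotropic. In each row of Table~\ref{tab:orb} the
first orbit and its complement are $G$-stable sets with six and nine
elements, in some order. Let $S_6$ and $S_9$ be the corresponding sums of
exceptional curves. We have
\[
 \tfrac12\big(x\,h(\ell)+yE_0+zS_6+z'S_9\big)^2
 =\ell^2x^2-(y^2+6z^2+9z'^2).
\]
The ternary form in brackets is anisotropic only over $\rr$ and $\qq_3$. By
the Hasse--Minkowski theorem it represents over $\qq$ every positive integer
which is not of the form $9^i(9j+3)$. This applies to $\ell^2$, which is prime
to $3$ if $n=2$ and is congruent to $6$ modulo $9$ if $n=3$.

\subsubsection*{Step~3: every invariant fibration has positive rank}
Let $F\in\Lambda$ be a primitive nef isotropic class. Let $M=F^\perp/\zz F$,
where the orthogonal complement is taken in $N$, and let $R\subset M$ be the
root lattice generated by the components of the fibers. We claim that
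\begin{equation}\label{proper}
 R_\qq^G\neq M_\qq^G .
\end{equation}
The space $\Lambda_\qq$ is the orthogonal sum of $M^G_\qq$ and a hyperbolic
plane. Thus $M_\qq^G$ has dimension at most three and its discriminant has
odd valuation at $p$. It is then enough to show that $R^G\otimes\zz_p$ is
unimodular.

Since $p$ does not divide $|G|$, the lattice $R^G\otimes\zz_p$ is an
orthogonal summand of $R\otimes\zz_p$, and its discriminant group is the
$G$-invariant part of that of $R\otimes\zz_p$. The latter is a direct sum of
cyclic groups, one for each fiber of type $I_r$ with $p\mid r$. Suppose that
it has a non-zero invariant element, and choose a fiber where this element
has a non-zero component. The stabilizer of the fiber acts on its $r$-gon of
curves. A reflection of the $r$-gon acts as $-1$ on the discriminant group,
so the stabilizer acts by rotations. As its order is prime to $p$, it has at
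least $p$ orbits. The sums over the corresponding $G$-orbits span a subspace
of $R^G_\qq$ of dimension at least $p-1\geq6$, which is impossible. This
proves~\eqref{proper}.

By~\eqref{proper} there is $u\in(\Lambda\cap F^\perp)\setminus\qq F$ which is
orthogonal to $R^G$. Being $G$-invariant, $u$ is orthogonal to all of $R$. By
Lemma~\ref{translation} it only remains to find $F$ with $F\cdot E_0\neq0$.
By Lemma~\ref{weyl}, any primitive isotropic $v\in\Lambda$ gives, up to sign,
a primitive nef isotropic class $F=w(v)\in\Lambda$, where $w$ commutes with
$G$ and so preserves $\Lambda$. We now choose $v$.

\subsubsection*{Step~4: the choice of $v$ for $n=2$}
We first show that $x^2\equiv0\pmod4$ for every $x\in\Lambda$ orthogonal to
$E_0$ and $\delta$. Since $e_\ell=e_1+e_2\neq0$, we can write $x=(c\ell;m)$,
where $c\in\qq$ has odd denominator and $m_0=0$. By Lemma~\ref{lattice} the
function $m+c(1_{V_1}+1_{V_2})$ modulo two is linear. It is invariant under
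$G_0$, hence it is zero. Thus $m$ takes a constant value $z\equiv c\pmod2$ on
$(V_1\cup V_2)\setminus0$ and even values $2z_a$ on the other nine points.
The equality $x\cdot\delta=0$ reads $3z+\sum z_a=0$, so that
$\sum z_a^2\equiv c\pmod2$. Therefore
\[
 x^2=c^2(2\mu^2-1)-3z^2-2\sum z_a^2\equiv c^2-3c^2-2c^2\equiv0\pmod4 .
\]

The classes $E_0$ and $\delta$ span an even lattice of determinant $15$,
which over $\zz_2$ is a hyperbolic plane $U$. So
$\Lambda\otimes\zz_2=U\oplus U^\perp$, where all squares in $U^\perp$ are
divisible by four and hence all products are even. Let $(x_1,x_2)$ be the
coordinates of the $U$-component of $x$ in a standard basis of $U$. Then
\[
 x^2/2\equiv x_1x_2,\qquad x\cdot x'\equiv x_1x_2'+x_2x_1'\pmod2 .
\]
In particular both coordinates of $E_0$ are odd.

The smooth quadric of isotropic lines in $\Lambda_\qq$ has a rational point
by Step~2, so its rational points are dense in its $2$-adic points.
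Approximating a standard basis vector of $U$, we find a primitive isotropic
$v\in\Lambda$ with $v\cdot\Lambda\not\subset2\zz$. The same holds for
$F=w(v)$. As $F^2=0$, exactly one of the two coordinates of $F$ is odd. Hence
$F\cdot E_0$ is odd.

\subsubsection*{Step~5: the choice of $v$ for $n=3$}
Here $\Lambda$ has rank four. Since $S_9^2=9E_0^2$, the orthogonal
complements of $E_0$ and of $S_9$ in $\Lambda_\qq$ are isometric. If they are
anisotropic, then $F\cdot E_0\neq0$ for any choice of $v$. Otherwise we choose
$v$ orthogonal to $S_9$. The nine curves $E_a$ in $S_9$ form one orbit, so
they are all orthogonal to $v$. Thus the roots $w(E_a)$ lie in $R$ and
$w(S_9)\in R^G$.

Suppose that $F\cdot E_0=0$. Then also $E_0\in R^G$. By~\eqref{proper} the
lattice $R^G$ has rank at most one, so that $w(S_9)=\pm3E_0$ in $M$.
Intersecting with $w(E_a)$ we find that $3$ divides $2$. This contradiction
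completes the proof.
\end{proof}

\section{Hyperelliptic curves}\label{se-hyp}

\begin{theorem}\label{good}
A geometrically simple abelian surface over $k$ is isogenous over $k$ to an
abelian surface whose Kummer surface contains a good curve.
\end{theorem}
\begin{proof}
Let $L$ be a Galois invariant ample class. If $L^2$ is a square we apply
Proposition~\ref{square}. Otherwise, by Lemmas~\ref{pell} and~\ref{types},
there is either a good curve or a cluster. This proves the theorem for the
surfaces with no clusters.

Assume that there is a cluster. By Propositions~\ref{ranktwo}
and~\ref{rankone} we can assume that $\NS(\bar A)^{\Gal}$ has rank one and
that $A(k)$ contains a point $a$ of order two. Let $A'=A/\langle a\rangle$. A
non-zero Galois invariant class $\ell'$ on $A'$ pulls back to a rational
multiple of $\ell$, so that $2\ell'^2\in\ell^2\,\qq^{*2}$.
By~\eqref{cluster} the $2$-adic valuation of $\ell'^2$ is even. Again
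by~\eqref{cluster}, the surface $A'$ has no clusters, and the first part of
the proof applies to it.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
The statement only depends on the $k$-isogeny class of $A$.

\subsubsection*{Case~1: $\bar A$ is simple}
By Theorem~\ref{good} we can assume that $X$ contains a good curve $C$. Its
preimage under $\pi$ is reduced and geometrically irreducible, because $C$ is
not in the branch locus and $\bar A$ contains no rational curves. Its
normalization $\Gamma$ is a double cover of $C\cong\pp^1_k$. It comes with a
non-constant morphism $j\colon\Gamma\to A$ over $k$ which transforms the
covering involution into $-1$. As $\bar A$ is simple, the homomorphism
$J\Gamma\to A$ is surjective.

\subsubsection*{Case~2: $\bar A$ is not simple}
Here we use the curve of Mestre and Kuwata--Wang~\cite{Me,KW}. The surface
$\bar A$ has exactly two elliptic subgroups and they are not isogenous. So we
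can assume that $A=\Res_{K/k}E$, where $K=k[\theta]$ is an \'etale quadratic
algebra and $E$ has equation $y^2=x^3+ax+b$ over $K$. We denote conjugation
over $k(t)$ by a prime. The curves $E$ and $E'$ have different
$j$-invariants, hence $(a,a')\neq(0,0)$ and $(b,b')\neq(0,0)$. Put
\[
 s=t+\theta,\qquad u=\Big(\frac{s'}{s}\Big)^2,\qquad
 x=\frac{b'-bu^3}{u(au^2-a')},\qquad f=\frac{x^3+ax+b}{s^6}.
\]
We have $x'=ux$ and $x'^3+a'x'+b'=u^3(x^3+ax+b)$, so that $f\in k(t)$. If $x$
were a constant $c$, then $b'=0$, $ca'=0$ and $b=-ca$. As $E'$ is smooth,
this would give $b=b'=0$. Thus $x$, and likewise $x'$, is not constant. In
particular $f$ is not a square in $\bar k(t)$.

The point $(x,s^3y)$ of $E$ defines a $k$-morphism $j$ from the curve
$\Gamma\colon y^2=f(t)$ to $A$, with $j(t,-y)=-j(t,y)$. Its projections to
$E$ and $E'$ are not constant and these curves are not geometrically
isogenous, so $J\Gamma\to A$ is surjective. Multiplying $f$ by a square we
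can make it a polynomial.
\end{proof}

\begin{example}
Assume that $\NS(\bar A)=\zz L$, with $L^2=2d$ and $d$ odd, and let $(x,y)$
be the least positive solution of $y^2-2dx^2=1$. The form $e_L$ is
non-degenerate, so there are no curves of type~(II). A curve of type~(I)
gives a solution of the same equation. Hence the class $x\,h(L)-yE_0$ in the
proof of Lemma~\ref{pell} is itself a good curve, and we can take $f$ of
degree at most $2y$. For $d=1$ the surface is the Jacobian of a genus two
curve, which is mapped to it by $P\mapsto[2P-K]$. For $d=3,5,7$ the bounds on
the degree are $10$, $38$ and $30$.
\end{example}

\begin{example}\label{counter}
Let $a,b$ be independent variables, $K=\cc(a,b)$ and $k=\cc(a+b,ab)$. Let $A$
be the Weil restriction from $K$ to $k$ of the curve $y^2=x^3+a$. We show
that the conclusion of Theorem~\ref{main} fails for $A$.

Over $K$ the surface $A$ is a twist of $E\times E$, where $E$ is the curve
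$y^2=x^3+1$, and the twisting homomorphism is onto $\mu_6\times\mu_6$. The
only elliptic subgroups stable under this group are the two factors, and
$\Gal(K/k)$ exchanges them. Thus $A$ is simple over $k$.

Suppose that $j$ exists and let $D=j(\Gamma)$. Rational curves on a K3
surface do not move in characteristic zero, so that $D\subset E\times E$ is
defined over $\cc$. Being Galois invariant, $D$ is stable under
$\mu_6\times\mu_6$. The group $\mu_3\times\mu_3$ does not act faithfully on
$\pp^1$, so one of its non-trivial elements acts on $D$ as $\pm1$. Hence $D$
is a translate of one of the two factors, a contradiction.
\end{example}

\section{Rational points}\label{se-rp}

\begin{proof}[Proof of Theorem~\ref{points}]
Let $j\colon\Gamma\to A$ be given by Theorem~\ref{main}. For $t\in k$ with
$f(t)\neq0$, the point
\[
 P_t=j\big(t,\sqrt{f(t)}\big)
\]
is a $k$-rational point of the twist $A^{f(t)}$.

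An abelian variety over a finitely generated field of characteristic zero
has finitely many torsion points of bounded degree, as one sees by spreading
out and reducing at two closed points of different residue characteristics.
The surface $\bar A$ has at most three proper abelian subvarieties $B$,
including $0$, and none of the maps $\Gamma\to\bar A/B$ is constant. Hence,
for all but finitely many $t$, the image of $P_t$ in each $\bar A/B$ has
infinite order. For such $t$ the multiples of $P_t$ are Zariski-dense. Their
images in $X$ are $k$-rational, which proves~\eqref{p1}.

By Hilbert's irreducibility theorem, given a finite extension $k'$ of $k$,
there are infinitely many $t\in k$ such that $f(t)$ is not a square in $k'$.
We can thus choose $t_1,t_2,\dots$ such that the classes of the $f(t_i)$ in
$k^*/k^{*2}$ are distinct and each $P_{t_i}$ generates a Zariski-dense
subgroup. This proves~\eqref{p2}. The points $P_{t_i}$ are non-zero
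eigenvectors of $\Gal$ in $A(\bar k)\otimes\qq$ for distinct quadratic
characters. So they are linearly independent, which proves~\eqref{p3}.

To prove~\eqref{p4} we can assume that $\infty\in S$. Twisting $A$ and
$\Gamma$ does not change $X$, so we can also assume that $f(t_0)=1$ for some
$t_0\in\qq$. For $v\in S$ let $U_v\subset\qq_v$ be a small disc around $t_0$
on which $f$ has an analytic square root, and let $P_v\colon U_v\to A(\qq_v)$
be the resulting analytic map. Let $Z\subset\prod_{v\in S}A(\qq_v)$ be the
preimage of the closure of $(A/\pm1)(\qq)$. By weak approximation on the
line, for every $(t_v)\in\prod U_v$ the set $Z$ contains the closed subgroup
generated by $(P_v(t_v))_{v\in S}$.

Choose $r\geq1$ such that $rA(\rr)=A(\rr)^0$ and $rA(\qq_p)\cong\zz_p^2$ for
all primes $p\in S$. Since $J\Gamma\to A$ is surjective, no non-zero
invariant differential of $A$ vanishes on $\Gamma$. Thus the two coordinates
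of $\log(rP_v(t))$ have linearly independent derivatives on every open
subset of $U_v$.

At the real place it follows that no non-trivial character of the torus
$A(\rr)^0$ is constant along $rP_\infty(t)$. So for all but countably many
$t$ this point generates a dense subgroup of $A(\rr)^0$. A torus and
pro-$p$ groups for distinct primes have no non-trivial common quotients.
Hence $Z$ contains
\[
 A(\rr)^0\times\prod_{p\in S}
 \big\{\,z\cdot rP_p(t)\ :\ z\in\zz_p,\ t\in U_p\,\big\}.
\]
At a prime $p$, the Jacobian determinant of $(z,t)\mapsto z\log(rP_p(t))$ is
$z$ times the Wronskian of the two coordinates, which is not identically
zero. By the inverse function theorem each factor above has non-empty
interior. The map from $A$ to $X$ is \'etale away from $A[2]$,
and~\eqref{p4} follows.
\end{proof}

\end{document}
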